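\documentclass[a4paper,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[UKenglish]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[top=2cm,bottom=3cm,left=2.5cm,right=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{claim}{Claim}

\newcommand{\var}{\operatorname{var}}
\newcommand{\Li}{\operatorname{Li}_2}
\newcommand{\Po}{\operatorname{Po}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}

\title{The WalkSAT threshold of random $k$-SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
WalkSAT searches for a satisfying assignment of a Boolean formula by repeatedly picking a uniform violated clause and flipping a uniform variable in it.
It was predicted in 2003 that, on a random $k$-SAT formula with $n$ variables, its running time jumps from linear to exponential at a clause density asymptotic to $2^k/k$.
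The rigorous bounds on this density were a factor of order $\ln^2k$ apart.
We prove the prediction and identify the running time on both sides.
At density $c\cdot2^k/k$, up to errors in the constants that vanish as $k\to\infty$, the following holds with high probability.
If $c<1$, the algorithm stops after $(n/k)\cdot\ln(1/(1-c))$ flips.
If $c>1$, a run of $n$ flips succeeds with probability $\exp(-\zeta(c)\cdot n/k)$ for an explicit $\zeta(c)>0$, and longer runs do no better per flip.
\end{abstract}

\section*{Introduction and main results}

The \emph{WalkSAT} algorithm looks for a satisfying assignment of a formula in conjunctive normal form.
It starts from a uniform assignment $\sigma_0$.
At step $t\geq1$, if $\sigma_{t-1}$ violates some clause, it selects a violated clause uniformly, picks a variable $x_t$ of that clause uniformly, and flips it to obtain $\sigma_t$.
If $V(\sigma)$ denotes the number of clauses violated by $\sigma$, its running time is
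\[\tau=\inf\{t\geq0:V(\sigma_t)=0\}.\]
The algorithm is due to Papadimitriou \cite{papadimitriou}, who showed that it solves $2$-SAT in quadratic expected time.
Sch\"oning \cite{schoning} restarted it every $3n$ steps to obtain his worst-case bound for $k$-SAT on $n$ variables.
It is also the simplest of the local search methods used in practice \cite{selman}.
This paper is about its behaviour on random formulas.

\paragraph{WalkSAT on a random formula.}
Let $\Phi$ be a uniformly chosen set of $m=m(n)$ clauses, among the $2^k\binom nk$ clauses that involve $k$ distinct variables out of $n$.
The natural time scale and the natural density are
\[N=\frac nk\quad\text{and}\quad a=\frac mn\cdot\frac k{2^k}.\]
Using non-rigorous methods, Semerjian and Monasson \cite{semerjianmonasson} and Barthel, Hartmann and Weigt \cite{barthel} predicted that $\tau$ is linear in $n$ below a critical density and exponential above it, and that for large $k$ the transition takes place at $a=1+o_k(1)$.

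On the rigorous side, Alekhnovich and Ben-Sasson \cite{alekhnovich} proved a linear bound for $k=3$ and $m/n<1.63$.
For large $k$, Coja-Oghlan, Feige, Frieze, Krivelevich and Vilenchik \cite{cffkv} showed that WalkSAT is efficient when $a$ is at most a small multiple of $1/k$, and Coja-Oghlan and Frieze \cite{cojafrieze} extended this to $a\leq1/25$.
In the other direction, Coja-Oghlan, Haqshenas and Hetterich \cite{chh} proved that it needs at least $\exp(n/k^2)$ steps when $a$ exceeds a large multiple of $\ln^2k$.
To our knowledge, these are the best previous bounds.
Theorems \ref{thm:below} and \ref{thm:above} close the gap between them.

\subparagraph{Below the threshold.}
The number of violated clauses will follow the profile
\begin{equation}\label{eq:profile}
v_a(s)=a-1+\e^{-s},\quad s\geq0,
\end{equation}
which reaches zero if and only if $a<1$.

\begin{thm}\label{thm:below}
For each $\varepsilon\in(0,1)$, there exists $k_0$ such that the following holds for every $k\geq k_0$.
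If $a\leq1-\varepsilon$, then with high probability as $n\to\infty$,
\begin{equation}\label{eq:time}
\left|\frac\tau N-\ln\frac1{1-a}\right|\leq\varepsilon.
\end{equation}
Moreover, if $a\leq1/\varepsilon$, then with high probability,
\begin{equation}\label{eq:functional}
\max_{0\leq t\leq\min(\tau,N/\varepsilon)}\left|\frac{V(\sigma_t)}N-v_a\left(\frac tN\right)\right|\leq\varepsilon.
\end{equation}
\end{thm}

This is proved in Section \ref{sec:rejection}.

\subparagraph{Above the threshold.}
Let $\Li(\theta)=\sum_{j\geq1}\theta^j/j^2$, and for $c>1$ set
\[\zeta(c)=\max_{\theta\in[0,1]}\big(c\theta-\Li(\theta)\big)>0.\]
The maximum is attained at the unique $\theta_c\in(0,1)$ such that $-\ln(1-\theta_c)=c\theta_c$.
One has $\zeta(c)\sim(c-1)^2$ as $c\to1$, and $\zeta(c)=c-\pi^2/6+o(1)$ as $c\to\infty$.
We write $\mathbf P^\Phi$ for the law of the algorithm given the formula.

\begin{thm}\label{thm:above}
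For each $c>1$ and $\varepsilon>0$, there exists $k_0$ such that the following holds for every $k\geq k_0$.
If $a\geq c$, then with high probability as $n\to\infty$, the formula $\Phi$ satisfies
\begin{equation}\label{eq:upper}
\mathbf P^\Phi(\tau\leq t)\leq(t+1)\cdot\e^{-(\zeta(c)-\varepsilon)N}\quad\text{for all $t\geq0$.}
\end{equation}
If $a\to c$, then with high probability, it satisfies
\begin{equation}\label{eq:lower}
\mathbf P^\Phi(\tau\leq n)\geq\e^{-(\zeta(c)+\varepsilon)N}.
\end{equation}
\end{thm}

This is proved in Section \ref{sec:exponential}.
It follows that when $a\to c>1$, Sch\"oning's algorithm takes $\exp((\zeta(c)+o_k(1))\cdot n/k)$ steps, and that WalkSAT without restarts takes at least as many.
The failure is specific to WalkSAT, since another efficient algorithm succeeds up to $a=(1-o_k(1))\ln k$ \cite{fix}.
We do not treat small values of $k$, and we do not bound from above the length of a single run without restarts when $c>1$.

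The predictions of \cite{semerjianmonasson,barthel} come from treating $V(\sigma_t)$ as a Markov chain.
For large $k$, the functions $v_a$ and $\zeta$ are the fluid limit and the large deviation barrier of that chain, so these formulas are in substance theirs.
What is new here is the proof.

\paragraph{Heuristic for the appearance of \eqref{eq:profile}.}
Our starting point is the work of Blanc and Contat \cite{blanccontat} on a random burning process, in which each new fire is lit at a uniform unburned vertex.
They realise this choice by rejection from independent proposals, show that the rate of proposals obeys a closed integral equation, and identify the duration of the process with the explosion time of that equation.

WalkSAT also makes a uniform choice in a set that it modifies, and the same scheme applies.
Let every clause propose a flip at rate one, and reject the proposal if the clause is satisfied.
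Suppose that at time $u$ there are about $N\lambda(u)$ violated clauses, so that about $Ns(u)$ flips have been made, where $s'=\lambda$.
Each flip violates about $a$ new clauses.
A violated clause is repaired at rate $1$ by its own proposals, and at rate about $\lambda$ by those of other clauses.
This suggests that
\[\lambda(u)=a\cdot\e^{-u-s(u)}+a\int_0^u\e^{-(u-u')-(s(u)-s(u'))}\lambda(u')\dd u',\]
whose solution is $\lambda=v_a(s)$.
The number of proposals per flip is proportional to $1/v_a(s)$, which explodes at $s=\ln(1/(1-a))$ if $a<1$, and never otherwise.

We take from \cite{blanccontat} this scheme, and the use of a product martingale to estimate the probability that a region receives no point.
Their monotone iteration has no analogue here, because a flip can be undone.
Instead, we compute the exact conditional law of the clauses that have not yet been selected, and we show that few flips are undone.
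The latter step relies on expansion and Hall's theorem, as do \cite{cffkv,cojafrieze}.
Finally, to reach exponential times, we run the algorithm $k^2$ times on the same formula, which gives estimates strong enough for a union bound over all assignments.

\[***\]
\emph{In what follows, ``for large $k$'' means for all $k$ above a constant that depends only on parameters fixed beforehand, and inequalities are asserted for $n$ large given $k$.
We write $\sigma^x$ for $\sigma$ with the variable $x$ flipped, $\mathbf P^\Psi_\sigma$ for the law of WalkSAT started from $\sigma$ on a formula $\Psi$, and $\mathbb P$ for the joint law of the formula and the algorithm.
A Poisson variable with mean $\lambda$ is denoted by $\Po(\lambda)$.}
\[***\]

\section{Preliminary estimates}\label{sec:preliminary}

In this section, we pass to a Poisson formula, and we show that WalkSAT seldom flips a variable twice.
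If $m>2^kn$, the expected number of satisfying assignments is at most $2^n(1-2^{-k})^m\leq(2/\e)^n$, and \eqref{eq:upper} is trivial.
We therefore assume that $m\leq2^kn$.

\paragraph{The Poisson formula.}
Let $\mathcal C$ be the set of all $(2n)^k$ ordered $k$-tuples of literals, and let $\nu$ be the uniform measure on $\mathcal C$ with total mass $m$.
From now on, a formula is a finite multiset of tuples, two copies of a tuple count as different clauses, and WalkSAT flips the variable in a uniform position of the selected clause.

Let $\Pi$ be a Poisson process with intensity $\nu$.
Consider the event that $\Pi$ has exactly $m$ clauses, that none of them repeats a variable, and that no two have the same literals.
Conditionally on it, $\Pi$ is distributed as $\Phi$.
For fixed $k\geq3$, it has probability $\Omega(n^{-1/2})$, by Stirling's formula and because $(1-k^2/n)^m$ is bounded away from zero.
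We call an event \emph{negligible} if its probability is $o(n^{-1/2})$.
An event that is negligible for $\Pi$ thus has probability $o(1)$ for $\Phi$.

Let $F(\sigma)\subset\mathcal C$ be the set of tuples violated by $\sigma$, and let $\var(C)$ be the set of variables of $C$.
A tuple in $F(\sigma)$ is determined by its $k$ variables, which are arbitrary.
This gives the following facts:
\begin{itemize}
\item If $C\in F(\sigma)$, then $C\in F(\sigma')$ if and only if $\sigma$ and $\sigma'$ agree on $\var(C)$.
\item We have $\nu(F(\sigma))=aN$, and for every variable $x$,
\begin{equation}\label{eq:oneflip}
\nu\big(F(\sigma^x)\setminus F(\sigma)\big)=aN\cdot\left(1-(1-1/n)^k\right)\in[a(1-k/n),a].
\end{equation}
\end{itemize}

Say that a formula is \emph{$\eta$-expanding} if it has at most $2^{k+1}n$ clauses, and if every set $\mathcal S$ of at most $nk^{-4/3}$ clauses involves at least $(1-\eta)k\cdot\#\mathcal S$ variables.
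The next claim is a standard first moment bound, proved in Appendix \ref{sec:appendix}.

\begin{claim}\label{claim:expansion}
Fix $\eta\in(0,1)$. For large $k$, the event that $\Pi$ is not $\eta$-expanding is negligible.
\end{claim}

\paragraph{Stale steps.}
Given a set $A$ of variables, call step $t$ of a run \emph{$A$-stale} if $x_t\in A\cup\{x_1,\ldots,x_{t-1}\}$, and simply \emph{stale} when $A=\emptyset$.
The \emph{successor} of step $t$ is the next step that flips $x_t$, if there is one.
We will use the following observation twice:
\begin{equation}\label{eq:successor}
\parbox{0.85\textwidth}{Successors are stale, and distinct steps have distinct successors. The clause selected at step $t$ stays satisfied until the successor of $t$ is performed.}
\end{equation}
Set
\[T=2\lceil12N\ln k\rceil.\]
Given $\delta>0$, a run is \emph{$A$-ballistic} if, among its first $\min(\tau,T)$ steps, every stretch of at most $\lceil N\rceil$ consecutive steps contains at most $\delta N$ steps that are $A$-stale.
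It is \emph{ballistic} if it is $\emptyset$-ballistic.

\begin{prop}\label{prop:ballistic}
For all $\delta,K>0$, there exists $\eta>0$ such that the following holds for large $k$.
For every $\eta$-expanding formula $\Psi$, every assignment $\sigma$ and every set $A$ of at most $T$ variables,
\[\mathbf P^\Psi_\sigma(\text{the run is not $A$-ballistic})\leq T\e^{-KN}.\]
\end{prop}

\begin{proof}
For large $k$ we have $2T\leq n/\sqrt k$.
By the Markov property, it is therefore enough to show that if $\#A\leq n/\sqrt k$, then with probability at least $1-\e^{-KN}$, at most $\delta N$ of the first $\lceil N\rceil$ steps are $A$-stale.
We only consider these steps.
Let $X_t=\{x_1,\ldots,x_t\}$, and let $X$ be the set of all variables that they flip.

\medskip

\emph{Heavy clauses.}
Fix $\rho\in(0,1)$ and $\eta\leq\rho/2$, to be chosen at the end.
For a set $U$ of at most $n/\sqrt k$ variables, let $H(U)$ be the set of clauses with at least $\rho k$ positions in $U$.
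If $\mathcal S\subset H(U)$ has at most $nk^{-4/3}$ elements, then expansion gives
\[(1-\eta)k\cdot\#\mathcal S\leq\#U+(1-\rho)k\cdot\#\mathcal S,\]
so $\#\mathcal S\leq2\cdot\#U/(\rho k)$.
This is less than $\lfloor nk^{-4/3}\rfloor$ for large $k$, and hence $\#H(U)\leq2\cdot\#U/(\rho k)$.

In particular, $H(X)$ belongs to the family $\mathcal J$ of all sets of at most $j=3N/(\rho k)$ clauses.
For large $k$, we have
\[\#\mathcal J\leq\left(\frac{\e\cdot2^{k+1}n}j\right)^j\leq\e^{3N/\rho},\quad\text{and}\quad\#(H(A)\cup J)\leq\min\left(\frac{\delta N}5,nk^{-4/3}\right)\quad\text{for all $J\in\mathcal J$.}\]
By Hall's theorem, for each $J\in\mathcal J$ we can fix pairwise disjoint sets $O_J(C)\subset\var(C)$ of size $\lfloor(1-\eta)k\rfloor$, indexed by $C\in H(A)\cup J$.

\medskip

\emph{Counting the stale steps.}
A step that selects a clause $C\in H(A)\cup J$ is \emph{$J$-good} if it flips a variable of $O_J(C)$, and \emph{$J$-bad} otherwise.
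Step $t$ is a \emph{collision} if it is $A$-stale and selects a clause outside $H(A)\cup H(X_{t-1})$.
Let $n_J$ be the number of $J$-bad steps, and let $n_0$ be the number of collisions.

Take $J=H(X)$.
Every $A$-stale step is then $J$-good, $J$-bad or a collision.
Consider a $J$-good step whose clause $C$ is selected again later.
By \eqref{eq:successor}, it has a successor, which selects a clause other than $C$.
As this successor flips a variable of $O_J(C)$, it is not $J$-good, so it is $J$-bad or a collision.
Hence there are at most $\#(H(A)\cup J)+n_J+n_0$ steps that are $J$-good, and the number of $A$-stale steps is at most
\[\delta N/5+2n_0+2\max_{J\in\mathcal J}n_J.\]
Given the past, a step is a collision with probability at most $2\rho$.
For each fixed $J$, it is $J$-bad with probability at most $\eta+1/k\leq2\eta$.
A union bound over the set of steps concerned, and over $J$, gives
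\[\mathbf P^\Psi_\sigma\left(n_0\geq\frac{\delta N}5\right)\leq4^N(2\rho)^{\delta N/5}\quad\text{and}\quad\mathbf P^\Psi_\sigma\left(\max_{J\in\mathcal J}n_J\geq\frac{\delta N}5\right)\leq\e^{3N/\rho}\cdot4^N(2\eta)^{\delta N/5}.\]
We choose first $\rho$, then $\eta$, so small that both bounds are at most $\e^{-KN}/2$.
\end{proof}

\section{Rejection sampling}\label{sec:rejection}

In this section, we make the heuristic of the introduction rigorous, and we prove Theorem \ref{thm:below}.
Subsections \ref{subsec:clocks} and \ref{subsec:equation} will also be used for Theorem \ref{thm:above}.

\subsection{Clocks and records}\label{subsec:clocks}

Give each clause of $\Pi$ an independent Poisson clock of rate one, and mark each ring with a uniform position.
A ring is rejected if its clause is currently satisfied.
Otherwise, the variable in the marked position is flipped.
The accepted rings form a run of WalkSAT.
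Let $\Delta_t$ be the waiting time between steps $t-1$ and $t$, with $\Delta_{\tau+1}=\infty$.
With the convention $\infty\cdot0=0$, set
\[w_t(C)=\exp\left(-\sum_{s=1}^t\Delta_s\cdot\mathbf 1\big(C\in F(\sigma_{s-1})\big)\right)\quad\text{for $0\leq t\leq\tau+1$.}\]
This is the probability that a clock attached to $C$ would have had no accepted ring so far.
We then define
\[\Lambda_t=\int_{F(\sigma_t)}w_t\dd\nu\quad(t\leq\tau)\qquad\text{and}\qquad D_t=\int(w_{t-1}-w_t)\dd\nu\quad(1\leq t\leq\tau+1).\]
Note that $D_t=\Lambda_{t-1}(1-\e^{-\Delta_t})$, and in particular $D_{\tau+1}=\Lambda_\tau$.

The \emph{record} of the run is the list whose $t$-th entry consists of $\Delta_t$ and, if $t\leq\tau$, of the selected tuple, the marked position, and the previous steps at which the same clause was selected.
Let $\mathcal F_t$ be generated by $\sigma_0$ and the first $t$ entries.

We allow the run to be preceded by finitely many \emph{earlier runs} on the same formula, with independent clocks, each stopped after at most $T+1$ entries.
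In that case, their records are included in $\mathcal F_0$, and their steps count as previous steps in the record.
Let $\omega:\mathcal C\to[0,1]$ be the product of their final weights $w$, with $\omega=1$ if there is no earlier run, and set
\[\widehat D_t=\int\omega\cdot(w_{t-1}-w_t)\dd\nu.\]
The quantities $w_t$, $\Lambda_t$, $D_t$ and the notion of a stale step still refer to the current run only.
Let $I_t$ be the indicator that $t\leq\tau$ and that step $t$ selects a clause never selected before in any run.
For $t>\tau+1$, set $D_t=\widehat D_t=0$.

\begin{claim}\label{claim:posterior}
Conditionally on $\mathcal F_t$, on the event $(t\leq\tau)$, the clauses of $\Pi$ that have never been selected form a Poisson process with intensity $\omega w_t\dd\nu$.
Moreover, for any deterministic numbers $\theta_1,\theta_2,\ldots<1$, the process
\[\mathcal M_t=\prod_{s=1}^t(1-\theta_s)^{I_s}\cdot\exp\big(\theta_s\widehat D_s\big)\]
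is a martingale with respect to $(\mathcal F_t)_{t\geq0}$.
\end{claim}

\begin{proof}
Let $n_C$ be the multiplicity of the tuple $C$ in $\Pi$, and let $j_C$ be the number of distinct copies of $C$ in the records.
We compute the likelihood of the records given $\Pi$.
A wait of length $\Delta$ at $\sigma$ contributes the factor $\exp(-\Delta V(\sigma))$.
The selection of a new copy of $C$ contributes the number of copies not selected until then.
No other factor depends on $\Pi$, so the likelihood is proportional to
\[\prod_{C\in\mathcal C}\frac{n_C!}{(n_C-j_C)!}\cdot\big(\omega(C)w_t(C)\big)^{n_C}.\]
The prior is proportional to $\prod_C\nu(C)^{n_C}/n_C!$.
By Bayes' formula, the $n_C-j_C$ are independent Poisson variables with means $\nu(C)\omega(C)w_t(C)$, which is the first assertion.

Now work conditionally on $\mathcal F_t$, with $t\leq\tau$, and let $L=\int_{F(\sigma_t)}\omega w_t\dd\nu$.
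Count time $u$ from step $t$.
By the first assertion, the first rings of the violated clauses that have never been selected form a Poisson process with intensity $L\e^{-u}\dd u$.
In the time scale $z=L(1-\e^{-u})$, this is a unit rate process on $[0,L)$.
The other violated clauses are known and ring independently.
Let $Z$ be the time of their first ring in the scale $z$, with $Z=L$ if there are none.
Then $(\widehat D_{t+1},I_{t+1})$ has the law of $(\min(E,Z),\mathbf 1(E<Z))$, where $E$ is a standard exponential variable independent of $Z$.
Finally, for $\theta<1$,
\[\mathbb E\left[(1-\theta)^{\mathbf 1(E<Z)}\e^{\theta\min(E,Z)}\,\middle|\,Z\right]=\int_0^Z(1-\theta)\e^{-(1-\theta)z}\dd z+\e^{-(1-\theta)Z}=1.\qedhere\]
\end{proof}

\subsection{The integral equation}\label{subsec:equation}

The next proposition is a discrete form of the integral equation in the heuristic.
It is a deterministic statement about the record.
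Set $q=1-1/N$.

\begin{prop}\label{prop:equation}
Fix $\delta>0$. For large $k$, every ballistic run satisfies
\[\left|\Lambda_t+\sum_{s=1}^tq^{t+1-s}D_s-aN\right|\leq5\delta\cdot aN\quad\text{for all $t\leq\min(\tau,T)$.}\]
\end{prop}

\begin{proof}
For $1\leq t\leq\tau$, define $r_t$ by $\Lambda_t=q(\Lambda_{t-1}-D_t)+a+ar_t$.
We claim that
\begin{equation}\label{eq:errors}
|r_t|\leq2\quad\text{for every step $t$,}\qquad\text{and}\qquad|r_t|\leq\frac{t+2k}n\quad\text{if step $t$ is not stale.}
\end{equation}
Assume this for now.
Since $\Lambda_0=aN=q\cdot aN+a$, iterating the definition gives
\[\Lambda_t+\sum_{s=1}^tq^{t+1-s}D_s-aN=a\sum_{s=1}^tq^{t-s}r_s.\]
Cut the steps into stretches of length $\lceil N\rceil$, going backwards from $t$.
On the stretch of index $i\geq0$, the weights $q^{t-s}$ are at most $\e^{-i}$.
The stale steps therefore contribute at most $2\delta N/(1-\e^{-1})\leq4\delta N$ to $\sum_sq^{t-s}|r_s|$.
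The others contribute at most $N(T+2k)/n$, which is at most $\delta N$ for large $k$.
This gives the proposition.

We now prove \eqref{eq:errors}.
Let $\Lambda^-$, $L$ and $G$ be the integrals of $w_t\dd\nu$ over $F(\sigma_{t-1})$, over $F(\sigma_{t-1})\setminus F(\sigma_t)$ and over $F(\sigma_t)\setminus F(\sigma_{t-1})$, respectively.
Then $\Lambda^-=\Lambda_{t-1}-D_t$ and $\Lambda_t=\Lambda^--L+G$, so
\[ar_t=(G-a)+(\Lambda^-/N-L).\]
By \eqref{eq:oneflip}, the numbers $G$, $L$ and $\Lambda^-/N$ lie in $[0,a]$, whence $|r_t|\leq2$.

Suppose that step $t$ is not stale.
A tuple in $F(\sigma_t)\setminus F(\sigma_{t-1})$ contains $x_t$, and $x_t$ takes its new value for the first time.
Such a tuple has never been violated, so its weight is $1$, and \eqref{eq:oneflip} gives $|G-a|\leq ak/n$.

Next, let $X=\{x_1,\ldots,x_{t-1}\}$.
For $C\in F(\sigma_{t-1})$, the weight $w_t(C)$ only depends on $\var(C)\cap X$.
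The mass of the tuples of $F(\sigma_{t-1})$ that contain a variable $x$ is therefore the same for all $x\notin X$, and it equals $L$ because $x_t\notin X$.
Summing over $x\notin X$, we obtain
\[k\Lambda^--(n-\#X)L=\int_{F(\sigma_{t-1})}\big(k-\#(\var(C)\setminus X)\big)\cdot w_t(C)\dd\nu(C).\]
In a uniform tuple of $F(\sigma_{t-1})$, each position lies in $X$ or repeats an earlier variable with probability at most $(t+k)/n$.
The right-hand side is thus between $0$ and $aN\cdot k(t+k)/n=a(t+k)$.
As $0\leq\#X\cdot L\leq at$, we get $|k\Lambda^--nL|\leq a(t+k)$.
Dividing by $n$ gives $|\Lambda^-/N-L|\leq a(t+k)/n$, and \eqref{eq:errors} follows.
\end{proof}

\subsection{Functional convergence and running time}

We first prove \eqref{eq:functional}, and then deduce \eqref{eq:time}.
There is no earlier run in this subsection, so $\widehat D_t=D_t$.

\begin{proof}[Proof of \eqref{eq:functional}]
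Let $\delta=\varepsilon^2/8$.
By Claim \ref{claim:expansion} and Proposition \ref{prop:ballistic}, the run is ballistic outside a negligible event.
For large $k$ we have $N/\varepsilon\leq T$, so at most $2\delta N/\varepsilon$ of the steps $t\leq N/\varepsilon$ are then stale.
Below, $t$ ranges over the integers up to $\min(\tau,N/\varepsilon)$.

Let $W_t$ be the number of clauses violated by $\sigma_t$ that have already been selected.
To each such clause, associate the last step that selected it.
To each step $s\leq t$ with $I_s=0$, associate the previous step that selected the same clause.
The steps so obtained are distinct, and by \eqref{eq:successor} each has a successor at or before step $t$.
Hence
\begin{equation}\label{eq:repeats}
W_t+\sum_{s=1}^t(1-I_s)\leq\frac{2\delta N}\varepsilon.
\end{equation}

By Claim \ref{claim:posterior}, conditionally on $\mathcal F_t$, the variable $V(\sigma_t)-W_t$ is Poisson with mean $\Lambda_t\leq n$.
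By Chernoff's bound, outside a negligible event,
\begin{equation}\label{eq:poisson}
|V(\sigma_t)-W_t-\Lambda_t|\leq n^{2/3}\quad\text{for all $t$.}
\end{equation}

Now take all the $\theta_s$ equal to $\theta=\pm n^{-1/3}$ in Claim \ref{claim:posterior}.
Since $\ln(1-\theta)\geq-\theta-\theta^2$, we have $\ln\mathcal M_t\geq\theta\sum_{s\leq t}(D_s-I_s)-\theta^2t$.
By the maximal inequality, $\sup_t\ln\mathcal M_t\leq n^{1/3}$ outside a negligible event.
As $t\leq n$, this gives $|\sum_{s\leq t}(D_s-I_s)|\leq2n^{2/3}$ for all $t$.
Summing by parts, we get
\begin{equation}\label{eq:compensator}
\left|\sum_{s=1}^tq^{t+1-s}(D_s-I_s)\right|\leq4n^{2/3}\quad\text{for all $t$.}
\end{equation}

Finally, $\sum_{s\leq t}q^{t+1-s}=N(1-\e^{-t/N})+O(1)$.
Combining Proposition \ref{prop:equation} with \eqref{eq:repeats}, \eqref{eq:poisson} and \eqref{eq:compensator}, and using $a\leq1/\varepsilon$, we obtain
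\[\left|V(\sigma_t)-N\cdot v_a(t/N)\right|\leq\frac{7\delta N}\varepsilon+O(n^{2/3})\leq\varepsilon N.\]
All the exceptional events are negligible, so the result transfers from $\Pi$ to $\Phi$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:time}]
Let $s^*=\ln(1/(1-a))\leq\ln(1/\varepsilon)$.
The function $v_a$ is decreasing, and
\[v_a(s^*-\varepsilon)=(1-a)(\e^\varepsilon-1)\geq\varepsilon^2,\qquad v_a(s^*+\varepsilon)=-(1-a)(1-\e^{-\varepsilon})\leq-\varepsilon^2/2.\]
Apply \eqref{eq:functional} with $\varepsilon^2/4$ in place of $\varepsilon$.
If $\tau<(s^*-\varepsilon)N$, it gives $V(\sigma_\tau)>0$.
If $\tau>(s^*+\varepsilon)N$, it gives $V(\sigma_t)<0$ at $t=\lceil(s^*+\varepsilon)N\rceil$.
Both are impossible.
\end{proof}

\section{The exponential phase}\label{sec:exponential}

In this section, we prove Theorem \ref{thm:above}: the bound \eqref{eq:upper} in Subsection \ref{subsec:upper}, and the bound \eqref{eq:lower} in Subsection \ref{subsec:lower}.
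We fix $c>1$, write $\zeta=\zeta(c)$, and assume without loss of generality that $\varepsilon<\zeta$.

\subsection{Upper bound on the probability of success}\label{subsec:upper}

Proposition \ref{prop:equation} only covers $T$ steps, and a long run eventually reaches assignments that depend on the whole formula.
We will therefore show that stopping at step $T$ exactly is unlikely from \emph{every} starting point.
Let
\[\delta=\min\left(\frac1{16},\frac\varepsilon{24c}\right),\qquad p_0=\e^{-(\zeta-\varepsilon)N},\qquad p_1=\e^{-(\zeta-\varepsilon/3)N},\]
and let $\eta$ be given by Proposition \ref{prop:ballistic} with $K=\zeta$.

\begin{claim}\label{claim:stop}
Suppose that $a\geq c$, and let $\sigma$ be a fixed assignment. The following holds for large $k$.
\begin{itemize}
\item For a single run on $\Pi$ started from $\sigma$, and for each $t\leq T$, the probability that the run is ballistic and $\tau=t$ is at most $p_1$.
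\item Consider a run from $\sigma$ preceded by at most $k^2$ earlier runs from $\sigma$, and let $A_i$ be the set of variables flipped in the first $T$ steps of the $i$-th earlier run.
Conditionally on $\mathcal F_0$, the probability that the run is ballistic, is $A_i$-ballistic for all $i$, and has $\tau=T$, is at most $p_1$.
\end{itemize}
\end{claim}

Let us first see how this implies the desired bound.

\begin{proof}[Proof of \eqref{eq:upper}]
Fix $\sigma$, and perform $k^2$ runs from $\sigma$ on $\Pi$, one after the other.
Let $\mathcal E_j$ be the event in the second item of Claim \ref{claim:stop} for the $j$-th run.
It is determined by the records of the first $j$ runs, so
\[\mathbb P(\mathcal E_1\cap\dots\cap\mathcal E_{k^2})\leq p_1^{k^2}.\]
Now condition on $\Pi$, and suppose that it is $\eta$-expanding with $\mathbf P^\Pi_\sigma(\tau=T)>p_0$.
By Proposition \ref{prop:ballistic}, given the previous runs, each $\mathcal E_j$ has probability at least $p_0-k^2T\e^{-\zeta N}\geq p_0/2$.
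Comparing the two bounds, we get
\[\mathbb P\left(\text{$\Pi$ is $\eta$-expanding and $\mathbf P^\Pi_\sigma(\tau=T)>p_0$}\right)\leq\left(\frac{2p_1}{p_0}\right)^{k^2}=2^{k^2}\e^{-2\varepsilon kn/3}.\]
For large $k$, this is at most $4^{-n}$.
We take a union bound over the $2^n$ assignments and use Claim \ref{claim:expansion}.
Outside a negligible event, we then have $\mathbf P^\Pi_\sigma(\tau=T)\leq p_0$ for all $\sigma$.
By the Markov property at step $t-T$, it follows that
\[\mathbf P^\Pi(\tau=t)\leq p_0\quad\text{for all $t\geq T$.}\]

For the first $T$ steps, we use that $\sigma_0$ is independent of $\Pi$.
The first item of Claim \ref{claim:stop} and Proposition \ref{prop:ballistic} give
\[\mathbb P(\text{$\Pi$ is $\eta$-expanding and $\tau<T$})\leq Tp_1+T\e^{-\zeta N}\leq2Tp_1.\]
By Markov's inequality, $\mathbf P^\Pi(\tau<T)\leq p_0$ outside a negligible event.
Adding these bounds and returning to $\Phi$ gives \eqref{eq:upper}.
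\end{proof}

\begin{proof}[Proof of Claim \ref{claim:stop}]
Set $t=T$ in the second item.
We will show that, on the event considered in either item,
\begin{equation}\label{eq:mass}
\sum_{s=1}^{t+1}q^{t+1-s}\widehat D_s\geq(1-6\delta)\cdot aN.
\end{equation}
Assuming this, apply Claim \ref{claim:posterior} with $\theta_s=\theta_cq^{t+1-s}$ for $s\leq t+1$.
Since $1/(1-q^i)\leq1/(1-\e^{-i/N})\leq1+N/i$, we have
\[-\sum_{j\geq0}\ln\left(1-\theta_cq^j\right)=\sum_{i\geq1}\frac{\theta_c^i}{i(1-q^i)}\leq N\Li(\theta_c)-\ln(1-\theta_c).\]
On the event considered, we therefore have
\[\mathcal M_{t+1}\geq(1-\theta_c)\exp\Big(\big((1-6\delta)c\theta_c-\Li(\theta_c)\big)N\Big)\geq(1-\theta_c)\e^{(\zeta-\varepsilon/4)N}\geq\frac1{p_1}.\]
As $\mathbb E[\mathcal M_{t+1}\,|\,\mathcal F_0]=1$, the claim follows by Markov's inequality.

It remains to prove \eqref{eq:mass}.
Since $\tau=t$, we have $D_{t+1}=\Lambda_t$, and Proposition \ref{prop:equation} gives
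\[\sum_{s=1}^{t+1}q^{t+1-s}D_s\geq(1-5\delta)\cdot aN.\]
This settles the first item, where $\widehat D_s=D_s$.
For the second item, it is enough to show that
\begin{equation}\label{eq:overlap}
\sum_{s=1}^{T+1}q^{T+1-s}\big(D_s-\widehat D_s\big)\leq\delta\cdot aN.
\end{equation}
Recall that $D_s-\widehat D_s=\int(1-\omega)(w_{s-1}-w_s)\dd\nu$.
For each tuple $C$, the increments $w_{s-1}(C)-w_s(C)$ are non-negative, sum to at most $1$, and vanish unless $C\in F(\sigma_{s-1})$.
Let $\mathcal B=F(\sigma_0)\cup\dots\cup F(\sigma_T)$.
By \eqref{eq:oneflip}, we have $\nu(\mathcal B)\leq a(N+T)$.

\medskip

\emph{Early steps.}
For $s\leq T/2$, we have $q^{T+1-s}\leq\e^{-T/(2N)}\leq k^{-12}$.
These steps contribute at most $k^{-12}\cdot a(N+T)$ to \eqref{eq:overlap}.

\medskip

\emph{Late steps.}
Let $U_i$ be the set of variables outside $A_i$ that the current run flips exactly once, this flip being among its first $T/2$ steps.
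At most $\delta(T+N)\leq T/8$ steps are $A_i$-stale, so
\[\#U_i\geq T/2-2\cdot T/8\geq6N\ln k.\]
If $\omega(C)<1$, then $C$ is violated by an assignment $\sigma'$ reached within the first $T$ steps of an earlier run, say the $i$-th.
This assignment agrees with $\sigma$ on $U_i$, whereas for $s>T/2$, the assignment $\sigma_{s-1}$ differs from $\sigma$ on every variable of $U_i$.
So if also $C\in F(\sigma_{s-1})$ for some $s>T/2$, then $\var(C)\cap U_i=\emptyset$.

The set $\mathcal B$ is covered by $F(\sigma_0)$ and the $T$ sets $F(\sigma_s)\setminus F(\sigma_{s-1})$.
In the latter, one of the $k$ positions holds $x_s$.
Hence, for $k\geq6$,
\[\nu\{C\in\mathcal B:\var(C)\cap U_i=\emptyset\}\leq a(N+T)\left(1-\frac{\#U_i}n\right)^{k-1}\leq k^{-5}\cdot a(N+T).\]
Summing over $i$, the late steps contribute at most $k^{-3}\cdot a(N+T)$.
As $T=O(N\ln k)$, we obtain \eqref{eq:overlap} for large $k$.
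\end{proof}

\subsection{Lower bound on the probability of success}\label{subsec:lower}

We now assume that $a\to c$.
The plan is to start from the satisfying assignments and count, backwards, the runs that end there.
We need to know how many there are.
The following is a weak form of a result of Achlioptas and Coja-Oghlan, whose bound has a quantity exponentially small in $k$ in place of $k^{-2}$.

\begin{thm*}[\cite{achlioptascoja}]
Fix $c>0$ and suppose that $a\to c$. For large $k$, with high probability, $\Phi$ has at least $2^n(1-2^{-k})^m\e^{-n/k^2}$ satisfying assignments.
\end{thm*}

\begin{proof}[Proof of \eqref{eq:lower}]
\emph{A tilted profile.}
Given $\theta\in(0,\theta_c)$ and $S>0$, define for $s\in[0,S]$
\[\mu(s)=\frac1{1-\theta\e^{s-S}}\quad\text{and}\quad\lambda(s)=c-\int_0^s\e^{s'-s}\mu(s')\dd s'.\]
Then $\lambda(0)=c$ and $\lambda'=c-\lambda-\mu$.
With $z=\theta\e^{s-S}$, the integral equals
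\[\frac1z\ln\frac{1-\theta\e^{-S}}{1-z}\leq-\frac{\ln(1-\theta)}\theta<c.\]
Thus $y(s):=\lambda(s)/c$ stays in an interval $[y_*,1]$ with $y_*>0$.
Using $\mu-1=\theta\e^{s-S}\mu$, we compute
\[\mathcal I:=\lambda(S)+\int_0^S(\mu-1-\ln\mu)\dd s=c\theta-\Li(\theta)+(1-\theta)\lambda(S)+\Li\left(\theta\e^{-S}\right).\]
If we let $S\to\infty$ and then $\theta\to\theta_c$, then $\lambda(S)\to0$ and $\mathcal I\to\zeta$.
We fix $\theta$ and $S$ such that $\mathcal I\leq\zeta+\varepsilon/4$, and we set $\beta=\min(1,\varepsilon/(8S))$ and $R=\lfloor SN\rfloor$.

\medskip

\emph{Regular assignments.}
Let $b_x(\sigma)$ be the number of clauses in $F(\sigma^x)\setminus F(\sigma)$, and let $g_x(\sigma)$ be the number in $F(\sigma)\setminus F(\sigma^x)$, so that $V(\sigma^x)=V(\sigma)+b_x(\sigma)-g_x(\sigma)$.
Write $\pi_v(j)=\e^{-v}v^j/j!$.
For $y\in[y_*,1]$ and $v\geq0$, we have
\[Q(y,v):=\sum_{i,j\geq0}\pi_c(i)\pi_v(j)\cdot iy^{i-j}=cy\cdot\e^{c(y-1)+v(1/y-1)}\geq cy_*\e^{-c}.\]
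After division by $Q(y,v)$, the terms of this sum form the law of $(1+\Po(cy),\Po(v/y))$, with independent coordinates.
Given $M$ and $B$, let $\mathcal A(v)$ be the set of pairs $(i,j)$ with $1\leq i\leq B$ and $0\leq j\leq B$, with the extra condition $i\leq j$ if $v>M-1$.
We choose $M$, and then $B$, so large that this law gives mass at least $1-\beta/4$ to $\mathcal A(v)$, for all $y\in[y_*,1]$ and $v\in[0,M]$.
We then choose $\xi>0$ such that $\xi(B+1)^3y_*^{-B}\leq(\beta/4)\cdot cy_*\e^{-c}$.
None of these constants depends on $k$.

Call $\sigma$ \emph{regular} if $v:=V(\sigma)/N$ exceeds $M$, or if
\[\frac1n\cdot\#\{x:b_x(\sigma)=i\text{ and }g_x(\sigma)=j\}\geq\pi_c(i)\pi_v(j)-\xi\quad\text{for all $0\leq i,j\leq B$.}\]
Let $X(\sigma)$ be the set of variables $x$ with $(b_x(\sigma),g_x(\sigma))\in\mathcal A(v)$.
If $\sigma$ is regular and $v\leq M$, our choices ensure that
\begin{equation}\label{eq:regular}
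\frac1n\sum_{x\in X(\sigma)}b_x(\sigma)\cdot y^{b_x(\sigma)-g_x(\sigma)}\geq\left(1-\frac\beta2\right)Q(y,v)\geq\e^{-\beta}Q(y,v)\quad\text{for all $y\in[y_*,1]$.}
\end{equation}
They also ensure that $1\leq V(\sigma^x)\leq\min(MN,V(\sigma)+B)$ for all $x\in X(\sigma)$.

\medskip

\emph{Most assignments are regular.}
Fix $\sigma$, and consider the Poisson formula.
The set $F(\sigma)$ and the $n$ sets $F(\sigma^x)\setminus F(\sigma)$ are pairwise disjoint.
So the $b_x(\sigma)$ are independent Poisson variables with mean $c+o(1)$, independent of the violated clauses.
Given $V(\sigma)=vN\leq MN$, the $vn$ positions of the violated clauses hold independent uniform variables, and each $g_x(\sigma)$ is within $o(1)$ of $\Po(v)$ in total variation, uniformly in $v$.

Each count in the definition of regularity thus has conditional mean $(\pi_c(i)\pi_v(j)+o(1))n$.
It is a function of at most $(M+1)n$ independent variables, each of which affects it by at most $2$.
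By the bounded differences inequality \cite{mcdiarmid}, $\sigma$ fails to be regular with probability at most $(B+1)^2\exp(-\xi^2n/(8(M+1)))$.
For $\Phi$, this probability is therefore at most $\e^{-\gamma n}$, where $\gamma=\xi^2/(10(M+1))$.

For large $k$, a Hamming ball of radius $R$ has at most $\e^{\gamma n/4}$ elements.
By Markov's inequality, with high probability, at most $2^n\e^{-\gamma n/2}$ assignments lie within distance $R$ of one that is not regular.
Call a satisfying assignment \emph{good} if its ball of radius $R$ only contains regular assignments.
Since $\gamma$ does not depend on $k$, the theorem quoted above shows that for large $k$, with high probability,
\begin{equation}\label{eq:good}
\#\{\text{good satisfying assignments of $\Phi$}\}\geq2^n\e^{-(c+\varepsilon/4)N}.
\end{equation}

\medskip

\emph{Counting backwards.}
Let $h_t(\sigma)=2^n\cdot\mathbf P^\Phi(\tau\geq t\text{ and }\sigma_t=\sigma)$.
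Exactly $b_x(\sigma)$ of the clauses violated by $\sigma^x$ contain $x$, so $h_0=1$ and
\begin{equation}\label{eq:backward}
h_{t+1}(\sigma)\geq\sum_{x\in X(\sigma)}\frac{b_x(\sigma)}{k\cdot V(\sigma^x)}\cdot h_t(\sigma^x).
\end{equation}
Write $\lambda_t,\mu_t,y_t$ for the values of $\lambda,\mu,y$ at $t/N$, and define
\[\Gamma_0=1\quad\text{and}\quad\Gamma_{t+1}=\Gamma_t\cdot\mu_t\cdot\e^{1+\lambda_t-c-2\beta}.\]
Fix a good satisfying assignment $\sigma^\star$.
We prove by induction on $t\leq R$ that
\begin{equation}\label{eq:induction}
h_t(\sigma)\geq\Gamma_t\cdot y_t^{V(\sigma)}\quad\text{whenever $V(\sigma)\leq MN$ and $\sigma$ is within distance $R-t$ of $\sigma^\star$.}
\end{equation}
This holds for $t=0$.
Assume it for some $t<R$, and take $\sigma$ within distance $R-t-1$ of $\sigma^\star$, with $v=V(\sigma)/N\leq M$.
The induction hypothesis applies to $\sigma^x$ for each $x\in X(\sigma)$.
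The inequality $1/z\geq\e^{1-z}$, used with $z=(v+B/N)\mu_t/\lambda_t$, gives
\[\frac1{k\cdot V(\sigma^x)}\geq\frac1{n(v+B/N)}\geq\frac1n\cdot\frac{\mu_t}{\lambda_t}\cdot\e^{1-v\mu_t/\lambda_t-o(1)},\]
where the $o(1)$ is uniform in $t$ and $\sigma$.
We insert this in \eqref{eq:backward}, and apply \eqref{eq:regular} with $cy_t=\lambda_t$:
\[h_{t+1}(\sigma)\geq\Gamma_t\cdot y_t^{V(\sigma)}\cdot\mu_t\cdot\e^{1+\lambda_t-c-\beta-o(1)}\cdot\exp\left(v\left(\frac1{y_t}-1-\frac{\mu_t}{\lambda_t}\right)\right).\]
Now $(\ln y)'=\lambda'/\lambda=1/y-1-\mu/\lambda$, so the last factor equals $(y_{t+1}/y_t)^{V(\sigma)}\e^{o(1)}$.
The right-hand side is thus at least $\Gamma_{t+1}\cdot y_{t+1}^{V(\sigma)}$, which completes the induction.

In particular, \eqref{eq:induction} gives $h_R(\sigma^\star)\geq\Gamma_R$.
Since $\lambda-c=-\mu-\lambda'$, we have
\[\frac{\ln\Gamma_R}N\underset{n\to\infty}\longrightarrow\int_0^S(\ln\mu+1+\lambda-c-2\beta)\dd s=c-\mathcal I-2\beta S\geq c-\zeta-\frac\varepsilon2.\]
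Summing over the good satisfying assignments and using \eqref{eq:good}, we conclude that with high probability,
\[\mathbf P^\Phi(\tau=R)\geq2^{-n}\sum_{\sigma^\star}h_R(\sigma^\star)\geq\e^{-(\zeta+3\varepsilon/4+o(1))N}.\]
As $R\leq n$ for large $k$, this proves \eqref{eq:lower}, and Theorem \ref{thm:above} with it.
\end{proof}

\begin{thebibliography}{99}

\bibitem{achlioptascoja}
{\sc D.~Achlioptas and A.~Coja-Oghlan}, {\em Algorithmic barriers from phase transitions}, in Proc. 49th FOCS, 2008, pp.~793--802.

\bibitem{alekhnovich}
{\sc M.~Alekhnovich and E.~Ben-Sasson}, {\em Linear upper bounds for random walk on small density random 3-CNFs}, SIAM J. Comput., 36 (2007), pp.~1248--1263.

\bibitem{barthel}
{\sc W.~Barthel, A.~K. Hartmann, and M.~Weigt}, {\em Solving satisfiability problems by fluctuations: the dynamics of stochastic local search algorithms}, Phys. Rev. E, 67 (2003), 066104.

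\bibitem{blanccontat}
{\sc G.~Blanc and A.~Contat}, {\em Random burning of the Euclidean torus}, arXiv:2509.02562, 2025.

\bibitem{fix}
{\sc A.~Coja-Oghlan}, {\em A better algorithm for random $k$-SAT}, SIAM J. Comput., 39 (2010), pp.~2823--2864.

\bibitem{cffkv}
{\sc A.~Coja-Oghlan, U.~Feige, A.~Frieze, M.~Krivelevich, and D.~Vilenchik}, {\em On smoothed $k$-CNF formulas and the Walksat algorithm}, in Proc. 20th SODA, 2009, pp.~451--460.

\bibitem{cojafrieze}
{\sc A.~Coja-Oghlan and A.~Frieze}, {\em Analyzing Walksat on random formulas}, SIAM J. Comput., 43 (2014), pp.~1456--1485.

\bibitem{chh}
{\sc A.~Coja-Oghlan, A.~Haqshenas, and S.~Hetterich}, {\em Walksat stalls well below satisfiability}, SIAM J. Discrete Math., 31 (2017), pp.~1160--1173.

\bibitem{mcdiarmid}
{\sc C.~McDiarmid}, {\em On the method of bounded differences}, in Surveys in Combinatorics, Cambridge University Press, 1989, pp.~148--188.

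\bibitem{papadimitriou}
{\sc C.~H. Papadimitriou}, {\em On selecting a satisfying truth assignment}, in Proc. 32nd FOCS, 1991, pp.~163--169.

\bibitem{schoning}
{\sc U.~Sch\"oning}, {\em A probabilistic algorithm for $k$-SAT and constraint satisfaction problems}, in Proc. 40th FOCS, 1999, pp.~410--414.

\bibitem{selman}
{\sc B.~Selman, H.~A. Kautz, and B.~Cohen}, {\em Noise strategies for improving local search}, in Proc. 12th AAAI, 1994, pp.~337--343.

\bibitem{semerjianmonasson}
{\sc G.~Semerjian and R.~Monasson}, {\em Relaxation and metastability in a local search procedure for the random satisfiability problem}, Phys. Rev. E, 67 (2003), 066103.

\end{thebibliography}

\appendix

\section{Expansion}\label{sec:appendix}

Here we prove Claim \ref{claim:expansion}.
As $m\leq2^kn$, the probability that $\Pi$ has more than $2^{k+1}n$ clauses is exponentially small.
Next, let $1\leq s\leq nk^{-4/3}$, and reveal one by one the $ks$ positions of $s$ independent uniform tuples.
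Given the previous positions, each one repeats a variable with probability at most $ks/n\leq k^{-1/3}$.
If the tuples involve fewer than $(1-\eta)ks$ variables, then there are at least $\eta ks$ repeats.
The expected number of sets of $s$ clauses of $\Pi$ that fail to expand is therefore at most
\[\frac{m^s}{s!}\cdot2^{ks}\left(\frac{ks}n\right)^{\eta ks}\leq\left(\e k\cdot4^k\left(\frac{ks}n\right)^{\eta k-1}\right)^s\leq\left(\frac{ks}n\right)^s.\]
The last inequality holds because $\e k\cdot4^k\cdot k^{-(\eta k-2)/3}\leq1$ for large $k$.
Since $ks/n\leq1/2$, the sum of these bounds over $s$ is at most $\sum_{s\geq1}(ks/n)\cdot2^{1-s}=4k/n$, which is $o(n^{-1/2})$ as required.

\end{document}
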